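# FINITELY MANY DEGREES OF FREEDOM AT INFINITE REYNOLDS NUMBER FOR THE 2D STOCHASTIC NAVIER–STOKES EQUATIONS WITH FRICTION

Claude

*Autonomous unpublished manuscript*

We prove that the number of degrees of freedom of a randomly forced two-dimensional fluid with linear friction stays bounded as the viscosity tends to zero. The friction may be arbitrarily weak and the large-scale force arbitrarily strong. The force must contain a small white-noise component in one shell of wavenumbers, chosen independently of the viscosity. We bound, uniformly in the viscosity, the Hausdorff dimension of the sample measures, the number of nonnegative Lyapunov exponents and the number of determining modes. The first and last bounds also cover the damped Euler equations. Earlier bounds grow like the inverse of the viscosity. The proof combines two facts. An area-preserving map conserves the energy of fine-scale vorticity on average over orientations, and a tiny eddy placed on a fluid particle changes the orientation without disturbing the rest of the flow.

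**1. Introduction.** This work asks how many degrees of freedom a turbulent two-dimensional flow has. The ergodic theory of the stochastic Navier–Stokes equations, including the spectral gap of Hairer and Mattingly [13, 14], rests on the observation of Foias and Prodi [11] that viscosity contracts all but finitely many directions. The known bounds on the number of remaining directions diverge as the viscosity vanishes, as suggested by Kraichnan's picture [21] of the enstrophy cascade. We show that with friction, and for almost every realization of a suitable noise, there is no such divergence.

On $\mathbf T^2=\mathbf R^2/\mathbf Z^2$, consider the vorticity equation

$$
dw+(u\cdot\nabla w+\alpha w-\nu\Delta w)\,dt=f\,dt+dW,\qquad u=\mathcal Kw=\nabla^\perp\Delta^{-1}w. \tag{1}
$$

Here $\alpha>0$ is the friction, $\nu\in[0,1]$ is the viscosity, and $f$ is smooth with mean zero. The noise is $W=\sum_{k\ne0}q_ke_k\beta_k$, where $e_{\pm k}$ are the normalized cosine and sine with wavevector $k$, the $\beta_k$ are independent Brownian motions, and $q_k=q_{-k}\ge0$. Fix $Q_+\ge Q_->0$.

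ASSUMPTION 1. Only finitely many $q_k$ are nonzero. With $\mathfrak q_k=|k|^{-1}\exp(-\sqrt{\log|k|})$, one has

$$
q_k\le Q_+\mathfrak q_k\quad\text{for all }k,\qquad q_k\ge Q_-\mathfrak q_k\quad\text{for }N_*/4\le|k|\le2N_*.
$$

REMARK 1.1. Every forcing with finitely many modes, including $W=0$, satisfies the upper bound for some $Q_+$. The lower bound is then met by adding noise in the shell. The added enstrophy input is $O(e^{-2\sqrt{\log N_*}})$, which is as small as we wish.

The phase space $\mathcal X$ consists of the bounded vorticities with mean zero, metrized by the energy norm $\|w\|_{-1}=\|\mathcal Kw\|_{L^2}$. We use the standard pathwise theory; see [5, 28] for $\nu=0$. Equation (1) has a unique global solution in $\mathcal X$. This solution is smooth if $w_0$ is, and it depends continuously on $w_0$ in bounded subsets of $L^\infty$. We also write

$$
\omega_g(j)=\sup_{|h|\le e^{-j}}\|g(\cdot+h)-g\|_\infty,\qquad \|g\|_*=\sup_{j\ge0}\,(1+j)^2\omega_g(j).
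$$

An invariant probability measure $\mu$ defines a stationary solution $(w_t)_{t\in\mathbf R}$, with $w_t$ independent of the later increments of $W$. Its *sample measure* $\mu_W$ is the conditional law of $w_0$ given $W$. It describes the uncertainty about the flow that remains once the force is known.

In the next three theorems, $\alpha,f,Q_\pm$ are arbitrary, $N_*\ge N_0(\alpha,f,Q_\pm)$, and Assumption 1 holds. The constants depend only on $\alpha,f,Q_\pm,N_*$. In particular, **they do not depend on $\nu$**.

THEOREM 1.2. *There is $D<\infty$ such that, for every $\nu\in[0,1]$ and every invariant probability measure $\mu$ on $\mathcal X$, the measure $\mu_W$ is almost surely carried by a set of Hausdorff dimension at most $D$.*

THEOREM 1.3. *There is $D'<\infty$ such that, for every $\nu\in(0,1]$ and every invariant probability measure, the Lyapunov exponents of (1) in the energy norm almost surely satisfy*

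$$
\lambda_1+\dots+\lambda_k\le D'-\alpha k/4\qquad\text{for all }k\ge1.
$$

Thus the number of nonnegative exponents, their sum and the Kaplan–Yorke dimension are bounded uniformly in $\nu$. The third theorem says that a fixed number of modes determines the flow.

THEOREM 1.4. *There are $T,R_0>0$ and a Fourier multiplier $I$ of finite rank with the following property, for every $\nu\in[0,1]$. Let $w$ and $w'$ solve (1) with the same noise, from initial conditions of finite $\|\cdot\|_*$-norm. At each time $iT$, replace $w'$ by $w'+I(w-w')$ if this function has $\|\cdot\|_*$-norm at most $R_0$. Then, almost surely,*

$$
\limsup_{t\to\infty}t^{-1}\log\|w_t-w_t'\|_{-1}\le-\alpha/4.
$$

Without friction, the classical bound on the dimension of the attractor is that of Constantin, Foias and Temam [7]; see [8] for random attractors. With friction, Ilyin, Miranville and Titi [16] and Ilyin and Titi [17] bound the dimension and the number of determining modes by $C/\nu$. This order is attained by forces that depend on $\nu$. For the damped Euler equations, attractors and invariant measures are known to exist [5, 6], and dimension bounds for regularized models diverge as the regularization is removed [18]. Bai, Feng and Zhao [1] recently obtained gradient bounds and mixing when the friction is large and the noise is bounded. We know of no earlier viscosity-independent bound of the above kind for weak friction.

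There is an obstruction to the usual methods. The essential spectral radius of the linearized Euler flow is governed by the fastest stretching in the fluid [26], and weak friction does not compensate for it. Infinitely many directions can therefore expand over a given time interval. Our point is that these directions depend on the *future* noise, so that a perturbation created in the past is unlikely to find them. The conclusion agrees with the physical argument that friction makes small-scale vorticity passive [4, 24], and with the synchronization observed numerically in [19].

Section 2 explains the mechanism for passive transport. Section 3 derives the three theorems from a Lyapunov structure and a squeezing property. Section 4, the core of the paper, proves the squeezing property. Section 5 discusses the scope of the results, and the Appendix establishes the Lyapunov structure.

**2. A simplified setting: passive transport.** If we ignore viscosity and the feedback on the velocity, a perturbation $\zeta$ evolves into $e^{-\alpha t}\zeta\circ\Phi_t^{-1}$, where $\Phi_t$ is the flow of $u$. Consider a wave packet at $x$ with crests along the unit vector $\mathbf e$. Transport multiplies its energy by $|\nabla\Phi_t(x)\mathbf e|^{-2}$. This can be exponentially large. However, for $M\in SL_2(\mathbf R)$ and $\mathbf e_\vartheta=(\cos\vartheta,\sin\vartheta)$,

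$$
\int_0^\pi|M\mathbf e_\vartheta|^{-2}\,d\vartheta=\pi, \tag{2}
$$

because the integrand is the derivative of the angle of $M\mathbf e_\vartheta$. This identity is familiar from the theory of random flows [2, 29].

The following lemma makes the wave packet picture precise for flows with little regularity. Estimates of this type for smooth random maps appear in [3, 9]. Let $\Pi_N$ be the projection onto the modes $|k|\le N$, and put $\|\zeta\|_{-2}=\|\Delta^{-1}\zeta\|_{L^2}$.

LEMMA 2.1. *Let $\|\zeta\|_{-1}=1$, $\Pi_N\zeta=0$ and $1/N\le r\le1/4$. There is a positive measure $\mathfrak m$ on $\mathbf T^2\times S^1$, of mass at most $C$ and depending only on $\zeta$ and $r$, with the following property. Suppose that $\Phi$ is a smooth area-preserving diffeomorphism, $M:\mathbf T^2\to SL_2(\mathbf R)$, $|\nabla\Phi|,|M|\le L$, and $|\nabla\Phi(y)-M(x)|\le\varepsilon$ whenever $|x-y|\le2r$. Then*

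$$
\|\zeta\circ\Phi^{-1}\|_{-1}^2\le C\int|M(x)\mathbf e|^{-2}\,\mathfrak m(dx,d\mathbf e)+CL^6\big(\varepsilon^2+(rN)^{-2}\big), \tag{3}
$$

$$
\|\zeta\circ\Phi^{-1}\|_{-2}\le C\big(\varepsilon+L^2(rN)^{-1}\big). \tag{4}
$$

PROOF. Write $\zeta=\Delta\psi$, so that $\|\psi\|_{L^2}\le1/N$. Take a partition of unity $\chi_i$ subordinate to balls $B(x_i,r)$, and cutoffs $\tilde\chi_i$ equal to one on these balls and supported in $B(x_i,2r)$. Choose them with bounded overlap and with gradients at most $C/r$. Put $\psi_i=\chi_i\psi$ and $M_i=M(x_i)$. Let $\mathfrak m$ give mass $|\widehat{\nabla\psi_i}(k)|^2$ to $(x_i,k^\perp/|k|)$. Its total mass is at most $C$.

Define vector fields $F_i$ with mean zero by

$$
\hat F_i(k)=\frac{M_i^{-1}M_i^{-T}k}{|M_i^{-T}k|^2}\;k\cdot\widehat{\nabla\psi_i}(k).
$$

Then $\operatorname{div}F_i=\Delta\psi_i$ and $|\hat F_i|\le L^2|\widehat{\nabla\psi_i}|$. Hence $F_i=\nabla\psi_i+\nabla^\perp\phi_i$ with $\|\phi_i\|_{L^2}\le2L^2\|\psi_i\|_{L^2}$. Since $|M_i^{-T}k|=|M_ik^\perp|$, the integral in (3) equals $\sum_i\|M_iF_i\|_{L^2}^2$. The field

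$$
F=\sum_i\big(\nabla\psi_i+\nabla^\perp(\tilde\chi_i\phi_i)\big)=\sum_i\big(\tilde\chi_iF_i+\phi_i\nabla^\perp\tilde\chi_i\big)
$$

has divergence $\zeta$. Therefore $\zeta\circ\Phi^{-1}=\operatorname{div}((\nabla\Phi\,F)\circ\Phi^{-1})$, and $\|\zeta\circ\Phi^{-1}\|_{-1}\le\|\nabla\Phi\,F\|_{L^2}$. Replacing $\nabla\Phi$ by $M_i$ on the support of $\tilde\chi_i$ gives (3).

For (4), write $\langle\zeta\circ\Phi^{-1},g\rangle=-\int(\nabla\Phi\,\nabla\psi)\cdot(\nabla g)\circ\Phi$. Mollifying $\nabla\Phi$ at scale $r$ costs $C\varepsilon\|\nabla g\|_{L^2}$. After an integration by parts, what remains is at most $C(L/r+L^2)\|\psi\|_{L^2}\|g\|_{H^2}$. □

So if $\mathbf E|\nabla\Phi_T(x)\mathbf e|^{-2}\le e^{o(T)}$ uniformly in $x$ and $\mathbf e$, any positive friction contracts a given high-frequency perturbation. For independent random maps this follows from (2), provided the first map gives the direction a bounded density. For a fluid it does not follow, because the later flow depends on the earlier one and could be correlated with the direction. Theorem 4.1 below deals with this difficulty.

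**3. Degrees of freedom under a Lyapunov structure.** From now on, $c$ and $C$ denote positive constants depending only on $\alpha,f,Q_\pm$. We assume that $N_*$ is large, and set

$$
n=\log N_*,\qquad K=n^{1/16},\qquad T=\lfloor K^{11}\rfloor.
$$

We write $(\mathcal F_t)$ for the underlying filtration.

The first ingredient is proved in the Appendix. Since $\|\nabla u\|_\infty\le C\|w\|_*$, it shows in particular that stationary velocities are Lipschitz, uniformly in $\nu$.

PROPOSITION 3.1. *There are $\rho<1$ and a Borel function $U:\mathcal X\to[1,\infty]$, which mollification does not increase, such that $\|w\|_*\le U(w)\le e^{C(1+\|w\|_*)}$ and the following holds. If $\|w_0\|_*<\infty$, then for all integers $l\ge0$,*

$$
U(w_{l+1})\le\rho U(w_l)+\Theta_l,\qquad\sup_{l\le t\le l+1}\|w_t\|_*\le U(w_l)+\Theta_l. \tag{5}
$$

*Here $\Theta_l\ge0$ is $\mathcal F_{l+1}$-measurable and $\mathbf E(\Theta_l^p\mid\mathcal F_l)\le C_p$ for every $p\ge1$. Every invariant probability measure is carried by $\{U<\infty\}$. The function $U$ and the constants $\rho,C_p$ do not depend on $\nu$ or $N_*$.*

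Markov's inequality with $p=13$ and a union bound give

$$
U(w_0)\le K^{1/2}\quad\Longrightarrow\quad\mathbf P\Big(\sup_{t\le T}\|w_t\|_*>K\Big)\le1/K. \tag{6}
$$

Given two smooth solutions $w,w'$ with the same noise, let $J_{s,t}$ be the propagator of

$$
\partial_t\xi+u\cdot\nabla\xi+\mathcal K\xi\cdot\nabla w'+\alpha\xi=\nu\Delta\xi. \tag{7}
$$

The difference $w'-w$ solves (7) exactly, and for $w'=w$ equation (7) is the linearization of (1). Pairing (7) with $\Delta^{-1}\xi$ kills the term containing $w'$ and gives

$$
\|J_{s,t}\zeta\|_{-1}\le\|\zeta\|_{-1}\exp\int_s^t\|\nabla u\|_\infty. \tag{8}
$$

By the usual energy estimate, the same bound holds for the difference of two solutions that merely have finite $\|\cdot\|_*$-norm.

The second ingredient is proved in Section 4.

PROPOSITION 3.2 (Squeezing in probability). *There are $N$ and $C_*$, independent of $\nu$ and of the $q_k$, such that for smooth initial conditions with $U(w_0),U(w_0')\le K^{1/2}$ and every $\zeta\in H^{-1}$ with mean zero,*

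$$
\mathbf P\big(\|J_{0,T}\zeta\|_{-1}>e^{-\alpha T/2}\|\zeta\|_{-1}+C_*\|\Pi_N\zeta\|_{-1}\big)\le4/K. \tag{9}
$$

For $\zeta=w_0'-w_0$ we have $J_{0,T}\zeta=w'_T-w_T$. In this form, (9) extends to nonsmooth initial conditions by mollification.

3.1. *Tracking a solution.* We use the martingale law of large numbers in the following form. If an adapted sequence has conditional means at most $b$ and bounded conditional second moments, then the upper limit of its Cesàro means is almost surely at most $b$.

Put $\Lambda_i=\alpha T+\int_{iT}^{(i+1)T}\|\nabla u\|_\infty\,dt$. By (5), the upper Cesàro means of $\Theta_l^2$, $U(w_l)^2$ and $U(w_{iT})$ are at most $C$. Hence that of $\Lambda_i^2$ is at most $CT^2$. By the Cauchy–Schwarz inequality, if events $F_i$ have upper frequency at most $\kappa$, then

$$
\limsup_{m\to\infty}\frac1m\sum_{i<m}\Lambda_i\mathbf 1_{F_i}\le C\sqrt\kappa\,T. \tag{10}
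$$

Let $I$ have symbol $\chi(k/N)$, where $\chi$ is smooth and radial, takes values in $[0,1]$, equals $1$ on $|k|\le1$ and vanishes for $|k|\ge2$. Its kernel has $L^1$-norm at most $C$. Let $\mathcal V$ be the space of trigonometric polynomials with mean zero and degree at most $2N$. Let $R_0=c\log K$, with $c$ so small that $\|w\|_*\le R_0$ implies $U(w)\le K^{1/2}$.

We now allow errors in the scheme of Theorem 1.4. Write $w'_i$ for the value of $w'$ just before the replacement at time $iT$, and put

$$
\xi_i=w_i'-w_{iT},\qquad r_i=\max\{\|\xi_i\|_{-1},e^{-\alpha iT}\}.
$$

Choose any $\mathcal F_{iT}$-measurable $y_i\in\mathcal V$ with

$$
\|y_i+I\xi_i\|_{-1}\le\varepsilon r_i. \tag{11}
$$

Restart $w'$ from $w_i'+y_i$ if $\|w_i'+y_i\|_*\le R_0$, and from $w_i'$ otherwise.

LEMMA 3.3. *There is $\varepsilon\in(0,1)$, independent of $\nu$ and of the $q_k$, such that for initial conditions of finite $\|\cdot\|_*$-norm, almost surely*

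$$
r_{i+1}\le2e^{\Lambda_i-\alpha T}r_i\quad\text{for all }i,\qquad\limsup_{m\to\infty}\frac{\log r_m}{mT}\le-\frac\alpha3.
$$

PROOF. After the restart, the difference has norm at most $2r_i$. The first claim therefore follows from (8).

The restart leaves $U$ below $U(w_i')+K^{1/2}$, and $\rho^TK^{1/2}\le1$. By (5), the upper Cesàro mean of $U(w_i')$ is thus at most $C$. Call $i$ good if $U(w_{iT})+U(w_i')\le c_1R_0$, where $c_1$ is a small constant. The indices that are not good have upper frequency at most $C/R_0$.

Let $i$ be good. Then $\|w_i'-I\xi_i\|_*\le R_0/2$ and $r_i\le CR_0$. All norms on $\mathcal V$ are equivalent, so for small $\varepsilon$ the replacement is accepted. The new difference $\zeta$ satisfies $\|\zeta\|_{-1}\le2r_i$ and $\|\Pi_N\zeta\|_{-1}\le\varepsilon r_i$. Take $\varepsilon\le e^{-\alpha T/2}/C_*$. By (9), with conditional probability at least $1-4/K$ we then have $r_{i+1}\le3e^{-\alpha T/2}r_i$.

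The events $F_i$ on which this last inequality fails have upper frequency at most $C/R_0+4/K$, which tends to zero as $K\to\infty$. In all cases,

$$
\log(r_{i+1}/r_i)\le\log3-\alpha T/2+\Lambda_i\mathbf 1_{F_i}.
$$

The second claim now follows from (10). □

3.2. *Proofs of the main theorems.*

PROOF OF THEOREM 1.4. Take $y_i=-I\xi_i$ in Lemma 3.3. Intermediate times are covered by (8), since $\Lambda_i=O(\sqrt i)$ almost surely. □

PROOF OF THEOREM 1.2. We show that a bounded number of bits per unit time suffices to track $w$. This is a data-rate argument in the spirit of [23].

Let $w$ be the stationary solution and let $w_0'=0$. Fix a finite $(\varepsilon/e)$-net $\mathcal Y$ of the unit ball of $(\mathcal V,\|\cdot\|_{-1})$. Put $s_i=\lceil\log r_i\rceil$. Let $\hat y_i\in\mathcal Y$ be the first point nearest to $-e^{-s_i}I\xi_i$, and let $y_i=e^{s_i}\hat y_i$. Then (11) holds. Moreover, $w_m'$ is a function of the noise and of the string $(s_i,\hat y_i)_{i<m}$.

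We have $s_{i+1}-s_i\le\Lambda_i+2$ and $s_i\ge-\alpha iT$. Hence, almost surely for all large $m$,

$$
|s_0|+\sum_{i<m-1}|s_{i+1}-s_i|\le2|s_0|+\alpha mT+2\sum_{i<m}(\Lambda_i+2)\le CmT.
$$

At most $e^{Hm}$ strings satisfy this bound, where $H=CT+\log|\mathcal Y|$ for a larger constant $C$.

Now shift time by $mT$. Lemma 3.3 provides sets $\mathcal C_m(W)$ of at most $e^{Hm}$ points, depending only on the noise, such that

$$
\mathbf P\big(\operatorname{dist}(w_0,\mathcal C_m(W))>e^{-\alpha mT/4}\big)\longrightarrow0.
$$

Choose a subsequence $m_j$ along which these probabilities are summable. Almost surely, $w_0$ belongs to

$$
\mathcal A(W)=\bigcup_{j_0}\bigcap_{j\ge j_0}\big\{g:\operatorname{dist}(g,\mathcal C_{m_j}(W))\le e^{-\alpha m_jT/4}\big\}.
$$

Thus $\mu_W(\mathcal A(W))=1$ almost surely. Each of the intersections has Hausdorff dimension at most $D=4H/(\alpha T)$, and so does their countable union. □

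PROOF OF THEOREM 1.3. For $\nu>0$ the stationary solution is smooth. Take $w'=w$. Then $J_{0,1}$ is compact on $H^{-1}$, and $\log^+\|J_{0,1}\|$ is integrable by (5) and (8).

We apply Ruelle's multiplicative ergodic theorem [25] to the $k$th exterior power. It states that, if $\lambda_1+\dots+\lambda_k>-\infty$, this sum is the growth rate of every $k$-vector outside a random proper closed subspace. Some wedge product of $k$ Fourier modes lies outside that subspace. It therefore suffices to bound the growth of volume on a fixed $k$-dimensional space $E$. We may assume that this volume never vanishes.

Let $d$ be the rank of $\Pi_N$. Choose an $\mathcal F_{iT}$-measurable orthonormal basis $\zeta_{i,1},\dots,\zeta_{i,k}$ of $J_{0,iT}E$ with $\Pi_N\zeta_{i,l}=0$ for $l>d$. By Hadamard's inequality, the logarithm of the volume increases during the $i$th block by at most

$$
\sum_l\log\|J_{iT,(i+1)T}\zeta_{i,l}\|_{-1}.
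$$

Every term is at most $\Lambda_i-\alpha T$. For $l>d$, let $F_{i,l}$ be the event that the $l$th term exceeds $-\alpha T/2$. By (9), these events have upper frequency at most $CK^{-1/2}+4/K$. By (10), the growth rate is at most $Cd-(k-d)_+\,\alpha/3$, which proves the claim. □

**4. The squeezing property.** The key estimate concerns the Euler equations.

THEOREM 4.1. *Let $\nu=0$ and let $w_0$ be smooth. Let $\Phi$ be the flow of $u$, and put $\mathcal G_0=\{\sup_{t\le T}\|w_t\|_*\le K\}$. Then, for every $x\in\mathbf T^2$ and every unit vector $\mathbf e$,*

$$
\mathbf E\big(|\nabla\Phi_T(x)\mathbf e|^{-2}\,\mathbf 1_{\mathcal G_0}\big)\le e^{CK^{10}}.
$$

The trivial bound is $e^{CKT}$. What matters is that $K^{10}=o(T)$.

4.1. *Proof of Proposition 3.2.* Let $w^0$ be the solution with $\nu=0$, started from $w_0$ and driven by the same noise. Write $u^0$ for its velocity and $\Phi^0$ for its flow. Let $\mathcal G$ be the event that $w$, $w'$ and $w^0$ have $\|\cdot\|_*$-norm at most $K$ on $[0,T]$. By (6), $\mathbf P(\mathcal G^c)\le3/K$.

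On $\mathcal G$, the estimate (8) gives $\|J_{s,t}\|\le L:=e^{CKT}$. Taking $C_*=L$, we may assume that $\Pi_N\zeta=0$ and $\|\zeta\|_{-1}=1$. Below, $o(1)$ denotes a quantity that tends to zero as $N\to\infty$ with $K$ fixed, uniformly on $\mathcal G$ and in $\nu$ and $\zeta$.

*Step 1: the feedback is negligible.* Let $\mathcal T_t$ be the propagator of $\partial_t\xi+u\cdot\nabla\xi=\nu\Delta\xi$. Let $\Phi^B$ be the flow of $dX=u\,dt+\sqrt{2\nu}\,dB$, with $B$ an independent Brownian motion. Then $\mathcal T_t\zeta=\mathbf E_B[\zeta\circ(\Phi^B_t)^{-1}]$.

By Lemma A.1, on $\mathcal G$ the matrices $\nabla u$ have a bound and a modulus of continuity depending only on $K$. The same is therefore true of $\nabla\Phi_t^B$, and $|\nabla\Phi^B_t|\le L$. Apply (4) with $M=\nabla\Phi_t^B$ and $r=N^{-1/2}$. This gives $\sup_{t\le T}\|\mathcal T_t\zeta\|_{-2}=o(1)$. We also have $\|\mathcal T_t\zeta\|_{-1}\le L$.

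Let $w'_r$ be the mollification of $w'$ at a scale $r$. For $\xi=\Delta\psi$,

$$
\mathcal K\xi\cdot\nabla w'=\operatorname{div}\big((w'-w_r')\nabla^\perp\psi-\psi\nabla^\perp w_r'\big).
$$

The $\|\cdot\|_{-1}$-norm of this term is at most

$$
\omega_{w'}(\log(1/r))\,\|\xi\|_{-1}+CKr^{-1}\|\xi\|_{-2}.
$$

For $\xi=\mathcal T_s\zeta$, this is $o(1)$ if $r$ tends to zero slowly enough. Duhamel's formula now yields

$$
\|J_{0,T}\zeta-e^{-\alpha T}\mathcal T_T\zeta\|_{-1}=o(1). \tag{12}
$$

*Step 2: small viscosity.* On $\mathcal G$,

$$
\frac d{dt}\|u-u^0\|_{L^2}^2\le CK\|u-u^0\|_{L^2}^2+4\nu K^2.
$$

By equicontinuity, $u-u^0\to0$ in $C^1$ as $\nu\to0$, uniformly on $\mathcal G$ and on $[0,T]$. Hence $\nabla\Phi_T^B$ is uniformly close to $\nabla\Phi_T^0$ when $\nu$ and $\sqrt\nu\sup_{t\le T}|B_t|$ are small. In any case both are bounded by $L$.

Use (3) with $M=\nabla\Phi_T^0$ and with $\varepsilon$ depending on $B$. We can choose $r$ and $\nu_0>0$, depending only on $K$, such that $CL^6\,\mathbf E_B\varepsilon^2\le1$ for $\nu\le\nu_0$. For large $N$, Jensen's inequality and Theorem 4.1 then give

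$$
\mathbf E\big(\|\mathcal T_T\zeta\|_{-1}^2\mathbf 1_{\mathcal G}\big)\le Ce^{CK^{10}}+2.
$$

Since $K^{10}=o(T)$, the probability that $\mathcal G$ holds and $\|\mathcal T_T\zeta\|_{-1}>\frac12e^{\alpha T/2}$ is at most $1/K$. Together with (12), this proves (9) for $\nu\le\nu_0$ and large $N$.

*Step 3: the remaining viscosities.* Let $\nu\ge\nu_0$. On $\mathcal G$, the energy inequality in $H^{-1}$ gives $\nu\int_0^T\|\mathcal T_t\zeta\|_{L^2}^2\,dt\le CL^2$. The $L^2$-norm is nonincreasing, so $\|\mathcal T_T\zeta\|_{L^2}^2\le CL^2/\nu_0$. Therefore

$$
\|\mathcal T_T\zeta\|_{-1}^2\le\|\mathcal T_T\zeta\|_{-2}\|\mathcal T_T\zeta\|_{L^2}=o(1),
$$

and (9) follows from (12). □

4.2. *Proof of Theorem 4.1.* We compare $\mathbf e$ with all nearby directions and then average by means of (2). The comparison uses a shift of the noise and Girsanov's theorem, as in [10]. Here, however, the shift only steers one direction along one trajectory. It does so with an eddy of diameter $1/N_*$. Such an eddy has a cost comparable to its rotation rate divided by the noise level in the shell, while its velocity is smaller by a factor $N_*$.

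We may assume that $\|w_0\|_*\le K$. Set

$$
\eta=e^{-\sqrt n}=e^{-K^8},\qquad\delta=\eta T^{-4},\qquad\tau=K^6,\qquad T_0=\lfloor K^9\rfloor,
$$

$$
n_1=n-K^{13},\qquad n_2=n-2K^{13}.
$$

We use the Littlewood–Paley blocks $P_i$, at frequency $e^i$, defined in the Appendix.

*The moving frame.* Let $X_t=\Phi_t(x)$. Translations act orthogonally on each pair $e_{\pm k}$. By Lévy's theorem, $\int_0^tdW_s(X_s+\cdot)$ therefore has the law of $W$. For the rest of this section we denote this process by $W$, and we write $w_t$ for $w_t(X_t+\cdot)$. Then

$$
dw+(b\cdot\nabla w+\alpha w)\,dt=f(X+\cdot)\,dt+dW,\qquad b=u-u(0),\qquad\dot X=u(0). \tag{13}
$$

The constant vector $u(0)$ drops out of the Sobolev energy estimates. So the classical theory gives a unique smooth solution of (13) for each continuous driving path with finitely many modes. This solution is a nonanticipating function of the path.

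Put $A_t=\nabla u_t(0)$. The angle $\vartheta_t$ and the length $l_t$ of $\nabla\Phi_t(x)\mathbf e$ satisfy

$$
\dot\vartheta=\langle A\mathbf e_\vartheta,\mathbf e_\vartheta^\perp\rangle,\qquad\frac d{dt}\log l=\langle A\mathbf e_\vartheta,\mathbf e_\vartheta\rangle. \tag{14}
$$

*The eddy.* Fix a nonzero radial Schwartz function $\varphi_0$ whose Fourier transform is nonnegative and supported in $1/2\le|k|\le1$. Let $\varphi$ be the periodization of $\varphi_0(N_*\,\cdot)$, multiplied by a constant so that $\varphi(0)=2$. Then, on the torus,

$$
|\nabla^j\varphi(y)|\le CN_*^j(1+N_*|y|)^{-4},\qquad j\le2.
$$

The function $\varphi$ is invariant under the rotation $\mathsf R$ by a right angle. Hence $\nabla\mathcal K\varphi(0)=\mathsf R$.

Let $u^\flat=\sum_{i\le n-3}P_iu$ and $b^\flat=u^\flat-u^\flat(0)$. For a scalar process $a$, put

$$
h=\dot a\,\varphi+a\,(\alpha\varphi+b^\flat\cdot\nabla\varphi).
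$$

The spectrum of $h$ lies in $N_*/4\le|k|\le2N_*$. Up to the time $\sigma=\inf\{t:\|w_t\|_*>K\}$, we have $|b^\flat(y)|\le CK|y|$, and therefore

$$
\|h\|_\infty+N_*\|h\|_{L^2}\le C(|\dot a|+K|a|). \tag{15}
$$

*The control.* Let $(\tilde w,\tilde X)$ solve (13) from the same initial condition, with $dW$ replaced by $dW+h\mathbf 1_{t\le\sigma}\,dt$. Fix $\theta_0\in[-\delta,\delta]$. Let $\tilde\vartheta$ solve the first equation of (14) on $[T_0,T]$, with $\tilde A=\nabla\tilde u(0)$ in place of $A$, starting from $\vartheta_{T_0}+\theta_0$. Put $\theta=\tilde\vartheta-\vartheta$.

Fix a smooth probability density $\beta$ with compact support in $(0,1)$. Let $a=0$ on $[0,T_0]$. Successively on the intervals $[t_j,t_{j+1}]$, where $t_j=T_0+j/T$, let

$$
a(t)=-T\beta(T(t-t_j))\,\theta(t_j)\,\mathbf 1_{|\theta(t_j)|\le\delta}.
$$

Then $a$ is adapted, $|a|\le\eta$ and $|\dot a|+K|a|\le C\eta T^{-2}$.

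On the spectrum of $h$ we have $q_k\ge c\eta/N_*$. By (15), the squared Cameron–Martin norm of the shift on $[0,T]$ is at most $CT^{-3}$. Its Girsanov density $Z$ thus satisfies

$$
\mathbf P(Z<1/e)\le e^{-cT^3}. \tag{16}
$$

Under $Z\cdot\mathbf P$, the process $\tilde w$ has the law that $w$ has under $\mathbf P$.

Put $\xi=\tilde w-w$ and $v=\mathcal K\xi$. Both vanish on $[0,T_0]$. Let $\sigma_*$ be the minimum of $T$, $\sigma$ and $\inf\{t:\|\tilde w_t\|_*>2K\}$. The three lemmas below say that the fine scales are weak, that the coarse scales do not feel the eddy, and that the particle feels only its rotation.

LEMMA 4.2. *There is an event $\mathcal E$, with $\mathbf P(\mathcal E^c)\le e^{-cT^3}$, on which $Z\ge1/e$ and*

$$
\omega_{w_t}(j)+\omega_{\tilde w_t}(j)\le\varepsilon_1(1+j)^{-2},\qquad j\ge n_2,\quad T_0\le t\le\sigma_*, \tag{17}
$$

*where $\varepsilon_1=\eta e^{CK^5}$.*

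LEMMA 4.3. *On $\mathcal E\cap\mathcal G_0$ one has $\sigma_*=T$ and, for $t\le T$,*

$$
|\tilde X-X|\le e^{-n/2},\qquad\sum_{i\le n_1}\|\nabla P_iv\|_\infty\le e^{-T},\qquad\|\nabla v\|_\infty\le C\varepsilon_1.
$$

LEMMA 4.4. *On $\mathcal E\cap\mathcal G_0$ one has $|\tilde A-A-a\mathsf R|\le\delta$ for $t\le T$.*

PROOF OF THEOREM 4.1. On $\mathcal E\cap\mathcal G_0$, Lemma 4.4 and (14) give

$$
|\dot\theta-a|\le CK|\theta|+\delta.
$$

Suppose that $|\theta(t_j)|\le\delta$. On $[t_j,t_{j+1}]$ we then have $\int a=-\theta(t_j)$ and $\int|a|\le\delta$. It follows that $|\theta|\le C\delta$ on this interval, and that $|\theta(t_{j+1})|\le CK\delta/T\le\delta$. By induction, $|\theta|\le C\delta$ on $[T_0,T]$.

Let $M$ be the propagator of $\dot M=AM$ from $T_0$ to $T$. Define the path functional

$$
F_{\theta_0}(w)=|M\mathbf e_{\vartheta_{T_0}+\theta_0}|^{-2}.
$$

The matrix $\mathsf R$ does not contribute to the second equation in (14). So $\log F_0(w)$ and $\log F_{\theta_0}(\tilde w)$ differ by at most $CKT\delta\le1$ on $\mathcal E\cap\mathcal G_0$. On this event, therefore, $F_0(w)\le e^2ZF_{\theta_0}(\tilde w)$. On $\mathcal G_0$ we always have $F_0(w)\le e^{CKT}$. Hence

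$$
\mathbf E\big(F_0(w)\mathbf 1_{\mathcal G_0}\big)\le e^2\,\mathbf EF_{\theta_0}(w)+e^{CKT-cT^3}.
$$

Average over $\theta_0\in[-\delta,\delta]$. By (2), the left-hand side is at most $C/\delta$. Finally, $|\nabla\Phi_T(x)\mathbf e|^{-2}\le e^{CKT_0}F_0(w)$ on $\mathcal G_0$, and $KT_0+\log(1/\delta)\le2K^{10}$. □

It remains to prove the lemmas.

PROOF OF LEMMA 4.2. Split $w$ into three parts, each transported by $b$ and damped at rate $\alpha$. They carry the initial condition, the force $f$ and the noise.

Before $\sigma_*$, the flow of $b$ distorts distances by at most $e^{CKT}$. For $j\ge n_2$ and $t\ge T_0$, the first two parts thus contribute to $\omega_{w_t}(j)$ at most

$$
CKe^{-\alpha T_0}(1+j)^{-2}+Ce^{-j+CKT}\le\eta(1+j)^{-2}.
$$

To the third part $z$ we apply Lemma A.2, with $\lambda=\lambda_0=\alpha$ and

$$
m(j)=\sup_{0\le i\le j}\Omega(i)e^{-c(j-i)/K}.
$$

This function is nonincreasing, and $|m'|\le cm/K$. So (21) holds before $\sigma_*$ if $c$ is small. By (20) and the inequality $\sqrt i\ge\sqrt j-\sqrt{j-i}$,

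$$
m(j)\le e^{CK}(1+j)^{1/2}e^{-\sqrt j}.
$$

Except with probability $e^{-T^3}$, we obtain

$$
\omega_{z_t}(j)\le e^{CK}T^2(1+j)^2e^{-\sqrt j}\qquad\text{for }t\le\sigma_*.
$$

Since $\sqrt{n_2}\ge\sqrt n-2K^5$, this gives the desired bound for $w$.

The same argument applies to $\tilde w$ under $Z\cdot\mathbf P$. On $\{Z\ge1/e\}$ we have $\mathbf P\le eZ\cdot\mathbf P$, so (16) finishes the proof. □

PROOF OF LEMMA 4.3. We work on $\mathcal E$, with $T_0\le t\le\sigma_*$. Put $\bar v=v-v(0)$ and $\bar f=f(\tilde X+\cdot)-f(X+\cdot)$. Subtracting the two velocity equations and solving for the pressure gives

$$
\partial_tv+b\cdot\nabla v+\alpha v=-\bar v\cdot\nabla\tilde u+\nabla\Delta^{-1}\operatorname{div}(v\cdot\nabla u+\bar v\cdot\nabla\tilde u)+\mathcal K(h+\bar f).
$$

We estimate this in the norm $\|\cdot\|_\diamond$ of Lemma A.1. Let $Y=\|v\|_\diamond+|\tilde X-X|$. By (15) and the location of the spectrum of $h$, we have $\|\mathcal Kh\|_\diamond\le Cn^2e^{-n}$. Lemma A.1(c) and Duhamel's formula along the flow of $b$ give

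$$
Y(t)\le C\int_0^te^{CK(t-s)}\big(KY(s)+n^2e^{-n}\big)\,ds.
$$

Hence $Y\le e^{-n+CKT}$. This proves the first bound.

The second bound follows because its left-hand side is at most $Ce^{n_1}\|v\|_\infty\le e^{-K^{13}+CK^{12}}$. By (17) and Lemma A.1(a), the blocks with $i>n_1$ contribute at most $C\varepsilon_1$ to $\|\nabla v\|_\infty$. This proves the third bound.

In particular, $\|\xi\|_\infty\le C\varepsilon_1$. Using this for $j\le n$ and (17) for $j\ge n$, we find $\|\xi\|_*\le Cn^2\varepsilon_1\le1$. Thus $\|\tilde w\|_*\le K+1$ up to time $\sigma_*$. By continuity in time, $\sigma_*=T$ on $\mathcal G_0$. □

PROOF OF LEMMA 4.4. Let $\varrho=\xi-a\varphi$. We must bound $\nabla\mathcal K\varrho_t(0)$ for $T_0\le t\le T$. By the choice of $h$,

$$
\partial_t\varrho+b\cdot\nabla\varrho+\alpha\varrho=-\bar v\cdot\nabla\tilde w+g,\qquad g=\bar f-a(b-b^\flat)\cdot\nabla\varphi. \tag{18}
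$$

The field $b-b^\flat$ vanishes at the origin, and by (17) its gradient is at most $C\varepsilon_1$. Since $|a|\le\eta\le\varepsilon_1$ and $|\tilde X-X|\le e^{-n/2}$,

$$
\|g\|_\infty+N_*^{-1}\|\nabla g\|_\infty\le C\varepsilon_1^2. \tag{19}
$$

In the notation of the Appendix,

$$
\nabla\mathcal K\varrho_t(0)=\sum_i\int_{\mathbf R^2}\kappa_i\,\varrho_t.
$$

For $i\le n_1$ we have $P_i\varphi=0$. By Lemma 4.3, these terms add up to at most $e^{-T}$.

For $i>n_1$, we solve (18) along the flow of $b$, starting only at $s_0=\max(T_0,t-\tau)$. Between times in $[s_0,t]$, the flow maps $\Psi$, lifted to $\mathbf R^2$, preserve area and fix the origin. They are bi-Lipschitz with constant $L=e^{CK\tau}$, and $n_1-\log L\ge n_2$. There are three contributions.

*The value at $s_0$.* It vanishes if $s_0=T_0$. Otherwise, by (17) and the bound $\omega_\varphi(j)\le C\min(1,e^{n-j})$, it contributes at most

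$$
Ce^{-\alpha\tau}\sum_{i>n_1}\omega_{\varrho_{s_0}}(i-\log L)\le Cn\varepsilon_1e^{-\alpha\tau}.
$$

*The term $\bar v\cdot\nabla\tilde w$.* As $\bar v$ is divergence-free,

$$
\int(\kappa_i\circ\Psi)\,\bar v\cdot\nabla\tilde w=-\int\big(\tilde w-\tilde w(0)\big)\,\bar v\cdot\nabla(\kappa_i\circ\Psi).
$$

We have $|\bar v(y)|\le C\varepsilon_1|y|$ and $|y|\le L|\Psi(y)|$. Also $|\tilde w(y)-\tilde w(0)|\le(1+e^i|y|)\,\omega_{\tilde w}(i)$. The integral is therefore at most

$$
C\varepsilon_1L^3\omega_{\tilde w}(i)\int(1+e^i|z|)\,|z|\,|\nabla\kappa_i(z)|\,dz\le C\varepsilon_1L^3\omega_{\tilde w}(i).
$$

Summing over $i>n_1$ and integrating in time gives $C\tau L^3\varepsilon_1^2$.

*The term $g$.* By (19), $\omega_{g\circ\Psi^{-1}}(i)\le C\varepsilon_1^2\min(1,LN_*e^{-i})$. The contribution is at most $C\tau n\varepsilon_1^2$.

Recall that $\varepsilon_1=\eta e^{CK^5}$, $\eta=e^{-K^8}$, $\tau=K^6$ and $L=e^{CK^7}$. The total is at most $\eta e^{-\alpha K^6/2}$, which is less than $\delta$ for large $K$. □

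**5. Discussion.** With friction and noise, the Foias–Prodi reduction to finitely many modes survives the inviscid limit. Viscosity is no longer what discards the small scales. They are discarded by friction, because transport does not increase their energy on average.

The results have definite limits. They concern sample measures and typical noise, and say nothing about the dimension of the whole random attractor. The constants are enormous, and we give no lower bound on the dimension. In particular, we do not prove that the flow is chaotic. For random diffeomorphisms in finite dimensions, the dimension of the sample measures is given by the Kaplan–Yorke formula under a nondegeneracy condition [22]. It would be interesting to know whether the same holds here.

Positive friction is used throughout. The lower bound in Assumption 1 is used only once, to make the eddy cheap in (16). We have not been able to remove it, and the case of the four forced modes of [13], with no noise at higher wavenumbers, remains open.

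## APPENDIX: A PRIORI BOUNDS ON THE DYNAMICS

Let $P_i$, $i\ge0$, be multipliers with symbols $p(e^{-i}k)$, where $p$ is smooth, radial and supported in $e^{-1}\le|k|\le e$. We choose $p$ so that $\sum_iP_i$ is the identity on functions with mean zero. Then $\nabla\mathcal KP_i$ is convolution over $\mathbf R^2$ with $\kappa_i(y)=e^{2i}\kappa(e^iy)$, where $\kappa$ is an even Schwartz function with zero integral. Put

$$
\|g\|_\diamond=\Big|\int g\Big|+\sup_{i\ge0}\,(1+i)^2\|P_ig\|_\infty.
$$

LEMMA A.1. *Let $g$ have mean zero.*

(a) *One has $\|P_ig\|_\infty+\|\nabla\mathcal KP_ig\|_\infty+e^i\|\mathcal KP_ig\|_\infty\le C\omega_g(i)$. Consequently $\|\nabla\mathcal Kg\|_\diamond\le C\|g\|_*$ and $\omega_{\nabla\mathcal Kg}(j)\le C\|g\|_*/(1+j)$ for $j\ge0$.*

(b) *If $|h|=e^{-j}$ with $j\ge0$, then*

$$
|\mathcal Kg(x+h)-\mathcal Kg(x)|\le C_0|h|\Big(\|g\|_\infty+\int_0^j\omega_g\Big).
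$$

(c) *For functions of any mean, $\|\cdot\|_\infty\le C\|\cdot\|_\diamond$, and multiplication and $\nabla\Delta^{-1}\operatorname{div}$ are bounded for $\|\cdot\|_\diamond$. Composition with an area-preserving map $\Psi$ that is bi-Lipschitz with constant $L$ has norm at most $CL$.*

PROOF. The kernels in (a) have zero integral, and $|g(x-y)-g(x)|\le(1+e^i|y|)\,\omega_g(i)$. This gives the first bound, and the other two follow by summation. For (b), use the bound on $\nabla\mathcal KP_ig$ when $i\le j$ and the bound on $\mathcal KP_ig$ when $i>j$.

In (c), the bounds on the supremum and on the multiplier are immediate. The product estimate follows from the paraproduct decomposition and $\sum_{l\ge i}(1+l)^{-4}\le C(1+i)^{-2}$. For composition we use Vishik's inequality [27],

$$
\|P_i((P_lg)\circ\Psi)\|_\infty\le CLe^{-|i-l|}\|P_lg\|_\infty.
$$

For $i\ge l$ it follows by differentiating. For $i<l$, write $P_lg=\operatorname{div}F$ with $\|F\|_\infty\le Ce^{-l}\|P_lg\|_\infty$, and use $(\operatorname{div}F)\circ\Psi=\operatorname{div}((\nabla\Psi)^{-1}F\circ\Psi)$. Summing over $l$ concludes the proof. □

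Let $\Omega(j)^2=\sup_{|h|\le e^{-j}}\mathbf E|W_1(h)-W_1(0)|^2$. By Assumption 1,

$$
\Omega(j)^2\le C\sum_{i\ge0}e^{-2\sqrt i}\min(1,e^{2(i-j)})\le C(1+j)e^{-2\sqrt j}. \tag{20}
$$

LEMMA A.2. *Let $b$ be an adapted, spatially smooth, divergence-free field, and let $\lambda_t\ge\lambda_0>0$ be adapted. Assume that both are continuous in time. Let*

$$
dz+(b\cdot\nabla z+\lambda z-\nu\Delta z)\,dt=dW,\qquad z_0=0.
$$

*Let $m\ge\Omega$ be nonincreasing on $[0,\infty)$, with $\log m$ Lipschitz and $\inf_je^{j/2}m(j)>0$. Suppose that, up to a stopping time $\sigma$,*

$$
|b(x+h)-b(x)|\,|m'(j)|\le\tfrac12\lambda\,|h|\,m(j)\qquad\text{for a.e. }h,\text{ where }|h|=e^{-j}. \tag{21}
$$

*Then there is a process $\ell\ge0$ such that, for all $j,s\ge0$,*

$$
\omega_{z_t}(j)\le C\lambda_0^{-1/2}\sum_{i\ge\lfloor j\rfloor}m((i-2)_+)\sqrt{1+i+\ell_t},
$$

$$
\mathbf P\Big(\sup_{t\le\sigma}\Big[\ell_t+\frac12\int_0^t\lambda\ell-\frac{\lambda_0t}4\Big]>s\Big)\le e^{-s}.
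$$

PROOF. Let $\gamma=\lambda_0/4$, and define

$$
Y(x,h)=\frac{z(x+h)-z(x)}{m(\log(1/|h|))},\qquad\ell=\log V,\qquad V=\iint_{\mathbf T^2\times\mathbf T^2}e^{\gamma Y^2}\,dx\,dh.
$$

The increment $z(x+h)-z(x)$ is transported by the divergence-free field $(b(x),\,b(x+h)-b(x))$ and diffuses in $x$. By (21), the derivative of the weight $m$ cancels at most half of the damping. Since $m\ge\Omega$, Itô's formula bounds the drift of $V$ by

$$
\iint\big[\gamma-(\lambda-2\gamma)\gamma Y^2\big]e^{\gamma Y^2}\le V\big(\gamma-\tfrac12\lambda\log V\big).
$$

The last step is Jensen's inequality. Thus $\exp(\ell_t+\int_0^t(\frac12\lambda\ell-\gamma))$, stopped at $\sigma$, is a nonnegative supermartingale starting from $1$. This gives the tail bound.

The bound on the modulus is the Garsia–Rodemich–Rumsey argument [12]. Consider two balls with radii in $[e^{-i-1},e^{-i}]$ and centers at distance at most $e^{-i}$. The averages of $z$ over them differ by at most $m((i-2)_+)$ times the average of $|Y|$ over a set of measure at least $ce^{-4i}$. By Jensen's inequality, this average is at most $C\gamma^{-1/2}\sqrt{1+i+\ell}$. Now telescope over $i$. □

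The next lemma is the reason why weak friction keeps the velocity Lipschitz. Like [20], it follows the evolution of a modulus of continuity. We apply a convex function to the modulus and integrate over the logarithmic scale.

Let $\mathsf G(s)=e^{2C_0s/\alpha}-1$. For $\bar j\in[1,\infty]$, define

$$
M(w)=\|w\|_\infty,\qquad S(w)=\int_0^{\bar j}\mathsf G(\omega_w(j))\,dj,\qquad R(w)=\sup_{0\le j\le\bar j}(1+j)^2\omega_w(j),
$$

$$
U^{\bar j}=R+S^3+e^{C_1M},\qquad\rho=e^{-\alpha/2},\qquad\varepsilon_0=e^{-\alpha/2}-e^{-\alpha}.
$$

The constant $C_1$ is chosen below. We write $M_0,S_0,R_0'$ for the values of $M,S,R$ at $w_0$.

LEMMA A.3. *Let $w=z+\varrho$ on $[0,1]$, where $z$ and $\varrho$ are spatially smooth with mean zero, $z_0=0$, and*

$$
\partial_t\varrho+\mathcal Kw\cdot\nabla\varrho+\alpha\varrho-\nu\Delta\varrho=g.
$$

*Put $F=\sup_{t\le1}\|z_t\|_*+\int_0^1\|g_t\|_*\,dt$. Then $M(w_t)\le e^{-\alpha t}M_0+F$. If moreover $F\le\varepsilon_0M_0+\Gamma$ with $\Gamma\ge0$, then*

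$$
U^{\bar j}(w_1)\le\rho U^{\bar j}(w_0)+Ce^{C\Gamma},\qquad\sup_{t\le1}R(w_t)\le U^{\bar j}(w_0)+Ce^{C\Gamma}.
$$

*The constants $C_1$ and $C$ depend only on $\alpha$.*

PROOF. The bound on $M$ is the maximum principle. For the rest we may take $\bar j<\infty$. Write $\omega(t,j)=\omega_{\varrho_t}(j)$, which is locally Lipschitz. By Lemma A.1(b), the velocity increments at distance $e^{-j}$ are at most $e^{-j}\mathsf s(t,j)$, where

$$
\mathsf s(t,j)=C_0\Big(M_0+2F+\int_0^j\omega(t,i)\,di\Big).
$$

At a point where $\omega$ is differentiable, choose a pair $x,x+h$ that realizes it, and follow both points backward along the flow. The viscous term has a favorable sign, because $x$ maximizes $\varrho(\cdot+h)-\varrho$. Hence, almost everywhere,

$$
\partial_t\omega+\mathsf s\,\partial_j\omega\le-\alpha\omega+\omega_g. \tag{22}
$$

Multiply (22) by $\mathsf G'(\omega)$ and integrate by parts on $[0,\bar j]$. The boundary term at $\bar j$ has a favorable sign, and $\partial_j\mathsf s=C_0\omega$. So

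$$
\frac d{dt}S(\varrho)\le\mathsf s(t,0)\,\mathsf G(\omega(t,0))+\int_0^{\bar j}\big[C_0\omega\mathsf G(\omega)-\alpha\omega\mathsf G'(\omega)+\omega_g\mathsf G'(\omega)\big]\,dj.
$$

By the choice of $\mathsf G$, we have $C_0\mathsf G\le\frac\alpha2\mathsf G'$. By convexity, $\omega\mathsf G'(\omega)\ge\mathsf G(\omega)$. Thus the first two terms in the bracket add up to at most $-\frac\alpha2\mathsf G(\omega)$. Let $\mathsf E=\exp(C(1+M_0+F))$. Using $\int_0^\infty\omega_g\le\|g\|_*$ and the analogous bound for $z$, we obtain

$$
S(\varrho_t)\le S(w_0)e^{-\alpha t/2}+\mathsf E,\qquad S(w_t)\le S(w_0)e^{-\alpha t/2}+\mathsf E. \tag{23}
$$

It follows that $\mathsf s\le\Sigma:=C(S_0+\mathsf E)$ on $[0,1]\times[0,\bar j]$. Since $\partial_j\omega\le0$, the inequality (22) remains true with $\Sigma$ in place of $\mathsf s$. For $j\ge C\Sigma$, integrate it along straight characteristics and use

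$$
(1+j)^2\le e^{\alpha t/2}(1+j-\Sigma t)^2,\qquad t\le1.
$$

For smaller $j$, use $\omega\le2(M_0+F)$. This gives

$$
R(w_t)\le e^{-\alpha t/2}R_0'+C(S_0+\mathsf E)^2\,\mathsf E. \tag{24}
$$

By (23), (24) and Young's inequality,

$$
R(w_1)+S(w_1)^3\le\rho(R_0'+S_0^3)+C\mathsf E^3,\qquad\sup_{t\le1}R(w_t)\le R_0'+S_0^3+C\mathsf E^3.
$$

Now assume that $F\le\varepsilon_0M_0+\Gamma$. Then $M(w_1)\le\rho M_0+\Gamma$, and $\mathsf E^3\le Ce^{C_2(M_0+\Gamma)}$ for some $C_2$. Take $C_1=2C_2$. By Young's inequality, each of $C\mathsf E^3$ and $e^{C_1M(w_1)}$ is at most $\frac\rho2e^{C_1M_0}+Ce^{C\Gamma}$. □

PROOF OF PROPOSITION 3.1. Let $U=U^\infty$. Its stated bounds and its behavior under mollification follow from the definition.

Suppose first that $w_0$ is smooth. Define $z$ as in Lemma A.2, with

$$
b=u,\qquad\lambda_t=\lambda_0+16C_0\|w_t\|_\infty,\qquad m(j)=C(1+j)^{-4},
$$

where $\lambda_0\ge\alpha$ is large. By (20) and Lemma A.1(b), the hypotheses of Lemma A.2 hold. Thus $\|z_t\|_*\le\varepsilon(1+\ell_t)$, where $\varepsilon=C\lambda_0^{-1/2}$. Moreover, the random variable $\Xi=\sup_{t\le1}(\ell_t+\frac12\int_0^t\lambda\ell)$ satisfies $\mathbf P(\Xi>\lambda_0/4+s)\le e^{-s}$.

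The function $\varrho=w-z$ solves the equation of Lemma A.3 with $g=(\lambda-\alpha)z+f$. Using $\|w_t\|_\infty\le M_0+F$, we get

$$
F\le\varepsilon(1+\lambda_0+3\Xi)+\|f\|_*+16C_0\varepsilon(M_0+F).
$$

If $32C_0\varepsilon\le\varepsilon_0$, it follows that $F\le\varepsilon_0M_0+\Gamma$, with

$$
\Gamma=2\varepsilon(1+\lambda_0+3\Xi)+2\|f\|_*.
$$

Given $p$, we can choose $\lambda_0$ so large that $\mathbf Ee^{pC\Gamma}\le C_p$. Consider the random variable

$$
\Theta=\big(U^{\bar j}(w_1)-\rho U^{\bar j}(w_0)\big)_++\Big(\sup_{t\le1}R(w_t)-U^{\bar j}(w_0)\Big)_+.
$$

It does not depend on $\lambda_0$. Lemma A.3 therefore shows that $\mathbf E\Theta^p\le C_p$ for every $p$, uniformly in $\bar j$ and $w_0$.

The functionals $M,S,R$ are lower semicontinuous for weak-$*$ convergence in $L^\infty$, and mollification does not increase them. By Fatou's lemma, the same moment bounds hold whenever $U^{\bar j}(w_0)<\infty$. Taking $\bar j=\infty$ and using the Markov property gives (5).

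Finally, for finite $\bar j$, the function $U^{\bar j}$ is finite on all of $\mathcal X$. Start from an invariant measure $\mu$ and iterate the one-step bound. The term $\rho^lU^{\bar j}(w_0)$ tends to zero almost surely, and the remaining terms have expectation at most $C$. Hence $\int U^{\bar j}\,d\mu\le C$. Letting $\bar j\to\infty$ shows that $\mu(U<\infty)=1$. □
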